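# Local equilibrium for nonintersecting β-random walks and random Young tableaux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the β-nonintersecting Poisson random walks, a lattice version of Dyson Brownian motion, reach a universal local equilibrium in the bulk. The result holds for every β > 0, for deterministic initial conditions, and at any time that diverges on the microscopic scale. The convergence is joint in space and time, at a fixed label or at a fixed position. As a consequence we obtain the local limit of random standard Young tableaux with an arbitrary limit shape, for the uniform measure and for all its Jack deformations.

The proof transfers to the lattice Bourgade's observable for the difference of two coupled systems, and its stochastic advection equation. A change of measure of vanishing entropy then makes the two systems coincide.

**Contents.** 1. Introduction. 2. Rigidity along the characteristics. 3. Stochastic advection equation. 4. Relaxation from a comparison principle. 5. Local statistics. Appendix.

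## 1. Introduction

### 1.1. Local equilibrium for repelling particles.

Dyson [Dys] predicted that his Brownian motion of eigenvalues equilibrates locally long before it does so globally. Erdős, Schlein and Yau [ESY] made this prediction the basis of a method for universality. It is now a theorem for general initial data [LSY], by way of the coupling introduced in [BEYY]. Bourgade [Bou] found an observable which reduces this coupling to a transport equation and gives optimal errors.

Dyson Brownian motion has a lattice version for each $\beta=2\theta>0$. For $\theta=1$ it consists of Poisson walks conditioned never to meet [KOR]. For general $\theta$ it comes from Jack polynomials [GS]. Huang [Hua] studied it with general initial data and proved the law of large numbers and the central limit theorem; see also [GH]. At the edge the lattice disappears in the limit, and the statistics are those of the continuous model. This is known for the discrete β-ensembles of [BGG] by [GuH], and recently for the dynamics by [Xu, HXX].

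In the bulk the lattice survives, so a comparison with the continuous model is not possible. To our knowledge, bulk universality from general initial data was known only for $\theta=1$. Gorin and Petrov [GP] proved it for the discrete-time walks by analyzing a determinantal kernel, and their theorem is a main input of Aggarwal's work on lozenge tilings [Agg]. For $\theta\neq1$ no such kernel is available. Equilibrium methods do not apply either, because for a general initial condition the law at a fixed time is not a log-gas.

We solve the problem for all $\theta$. Informally, the result is the following (see Theorem 1.3).

**Theorem.** *Start the β-nonintersecting Poisson walks from a deterministic configuration. Observe them around a point of the liquid region, at a time which diverges, however slowly. Then the trajectories converge locally to a process which depends only on β, the local density and the local speed.*

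The same theorem covers the deletion of a random standard Young tableau, one box at a time. Limit surfaces of such tableaux go back to Biane [Bia] and Pittel and Romik [PR], and Sun [Sun] related them to Boutillier's bead process [Bt]. Borga, Boutillier, Féray and Méliot [BBFM] proved local convergence to the bead process, using a determinantal formula from [GR]. Their result concerns uniform Poissonized tableaux whose shapes are dilations of one fixed diagram. Corollary 1.4 allows any limit shape and any $\theta$, and needs no Poissonization.

### 1.2. Results on nonintersecting walks.

Fix $\theta>0$. A *configuration* is a family $x=(x_k)_{k\in I}$, indexed by a finite interval of $\mathbb Z$, with $x_k\in\theta k+\mathbb Z$ and $x_{k+1}-x_k\ge\theta$.

**Definition 1.1.** A *Jack walk* is the Markov process in which $x_k$ jumps to $x_k+1$ at rate
$$r_k=\frac{a-bx_k}{1-bt}\prod_{j\ne k}\Big(1+\frac{\theta}{x_k-x_j}\Big),\qquad 0\le t<1/b. \tag{1.1}$$
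Here either $b=0<a$, or $b>0$ and $a/b-\max_kx_k(0)$ is a nonnegative integer.

The product in (1.1) is nonnegative, and it vanishes exactly when $x_{k+1}=x_k+\theta$. The case $b=0$ is the walk of [Hua]. When $b>0$ the particles stop at a wall located at $a/b$. We encode the configuration at time $t$ by its *complex velocity*
$$v_t(z)=\frac{a-bz}{1-bt}\prod_{k}\Big(1+\frac{\theta}{z-x_k}\Big)=\frac{a-bz-b\theta|I|}{1-bt}+\theta\sum_k\frac{r_k}{z-x_k}. \tag{1.2}$$
The second form is the partial fraction expansion. It shows that $v_t$ maps the upper half-plane $\mathbb H$ to the lower one.

**Assumption 1.2.** We are given a sequence of Jack walks with deterministic initial conditions, and scales $T_n\to\infty$, such that $v_0(T_nz)\to V(z)$ for all $z\in\mathbb H$. The limit $V$ is not an affine function with real coefficients.

If the unit of time is chosen so that $|v_0(\mathrm iT_n)|=1$, then convergence always holds along a subsequence, by Montel's theorem. The excluded limits correspond to initial data which at scale $T_n$ are empty, packed, or packed on a half-line. No relation between $T_n$ and the number of particles is required. As an example, suppose there are $T_n$ particles, $a=1$, $b=0$, and the empirical measure of the $x_k(0)/T_n$ tends to a probability measure $\mu$. Then $V(z)=\exp\big(\theta\int(z-c)^{-1}\mu(\mathrm dc)\big)$.

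A point $(\xi,\tau)$ with $\tau>0$ is *liquid* if
$$\zeta+\tau V(\zeta)=\xi \tag{1.3}$$
has a solution $\zeta\in\mathbb H$. Its *slope* is $v=V(\zeta)$, which satisfies $\operatorname{Im}v<0$. The density and the speed of the particles associated with a slope $v$ are
$$\rho=-\frac{\arg v}{\pi\theta}\in(0,1/\theta),\qquad u=-\frac{\operatorname{Im}v}{\pi\theta\rho}. \tag{1.4}$$

The walk seen from particle $k$ at time $t$ is $\Theta_k(t)=(x_{k+j}(t+s)-x_k(t))_{j,s}$. We write $\Theta^m_k(t)$ for its restriction to $|j|,|s|\le m$. Let $\mathbb G$ be the closure of $\mathbb Z+\theta\mathbb Z$, with the Haar measure that gives mass one to $[0,1)$.

**Theorem 1.3.** *For each $\theta>0$ and each $v$ with $\operatorname{Im}v<0$, there is a law $\mathbf P_{\theta,v}$ on families of trajectories $(\mathsf x_j(s))_{j\in\mathbb Z,s\in\mathbb R}$, with $\mathsf x_0(0)=0$, for which the following holds. Suppose that Assumption 1.2 holds and that $(E_n,t_n)/T_n$ converges to a liquid point with slope $v$. Fix $m\ge1$.*

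*(i) Fixed label. Let $k_n$ be deterministic, or determined by the walk up to time $t_n-T_n^{1/3}$. Assume that $(x_{k_n}(t_n)-E_n)/T_n\to0$ in probability. Then $\Theta^m_{k_n}(t_n)$ converges in total variation to the corresponding marginal of $\mathbf P_{\theta,v}$.*

*(ii) Fixed position. Let $E_n\in\mathbb G$, and let $k_n$ be the first label with $x_{k_n}(t_n)\ge E_n$. For $\psi$ bounded continuous and $F$ bounded measurable,*
$$\mathbb E\big[\psi(x_{k_n}(t_n)-E_n)\,F(\Theta^m_{k_n}(t_n))\big]\to\rho\,\mathbf E_{\theta,v}\Big[F\int_{\mathbb G\cap[0,g)}\psi\Big],\qquad g=-\mathsf x_{-1}(0). \tag{1.5}$$

*Under $\mathbf P_{\theta,v}$ the gaps at time $0$ form a stationary sequence with mean $1/\rho$.*

We construct $\mathbf P_{\theta,v}$ as a limit, and we have no explicit formula for it when $\theta\ne1$. The proof gives the rate of convergence (5.1), which we do not expect to be optimal. Discrete-time walks are not treated.

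### 1.3. Results on Young tableaux.

Let $\lambda$ be a partition of $n$ with at most $N$ rows, and set $x_i=\theta i-\lambda_i$ for $1\le i\le N$. Remove the last box of row $i$ with probability
$$\frac{\theta N-x_i}{n}\prod_{j\ne i}\Big(1+\frac\theta{x_i-x_j}\Big),$$
write $n$ in this box, and iterate. This produces a random standard tableau $\mathsf T$ of shape $\lambda$. For $\theta=1$ it is uniformly distributed, by the hook formula. For general $\theta$ these probabilities are Kerov's cotransition probabilities for Jack polynomials [Ker].

Let $\Xi_{\theta,v}$ be the point process of the jumps of the limit in Theorem 1.3(ii). Each jump is recorded by its starting position and its time.

**Corollary 1.4.** *Let $\lambda=\lambda^{(n)}$ be partitions of $n$ such that the empirical measure of the numbers $(\theta i-j)/\sqrt n$, $(i,j)\in\lambda$, converges weakly to a probability measure $\mathfrak c$. Set*
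$$V(z)=-z\exp\Big(-\theta\int\frac{\mathfrak c(\mathrm dc)}{(z-c)^2}\Big). \tag{1.6}$$
*Suppose that $E_n\in\mathbb G$ and that $(E_n,t_n)/\sqrt n$ converges to a liquid point of $V$ with slope $v$. Then the point process*
$$\Big\{\Big(\theta i-j-E_n,\ \frac{n-\mathsf T(i,j)}{\sqrt n}-t_n\Big):(i,j)\in\lambda\Big\}$$
*converges in distribution to $\Xi_{\theta,v}$.*

For $\theta=1$, square shapes give $V(z)=z^{-1}-z$, which attains every slope. For these shapes [BBFM] shows that the Poissonized tableau converges at each liquid point to the bead process. Hence $\Xi_{1,v}$ is the bead process, and it is the local limit of uniform tableaux for every limit shape.

### 1.4. Sketch of the proof.

Throughout, slopes lie in a fixed compact subset $\mathcal V$ of the lower half-plane. The constants $c,C$ depend only on $\theta$, on $\mathcal V$ and on the parameter $\kappa$ of Section 2. For $z\in\mathbb H$ we write $\eta=\operatorname{Im}z$ and $\phi_z(c)=\eta/|c-z|^2$.

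The complex velocity approximately solves the Burgers equation $\partial_tv+v\,\partial_zv=0$. Following its random characteristics, as in [HL, SW], gives rigidity of the particles up to powers of a logarithm.

The main step compares two walks $x$ and $y$ which have the same local slope $v$. For two coupled Dyson Brownian motions, the idea of [Bou] is to study the Stieltjes transform of the particles weighted by their displacements. That transform solves an advection equation with no singular term, and its imaginary part controls each displacement when all of them are nonnegative. For $x\le y$, we use the lattice version
$$f(z)=\sum_k\ \sum_{c\in\{x_k,x_k+1,\dots,y_k-1\}}\frac1{c-z}. \tag{1.7}$$
Its drift is $-v\,\partial_zf$ up to a small relative error (Lemma 3.3).

The continuous argument stops working at this point. On the lattice, $y_k-x_k$ is an integer subject to noise, so it does not become smooth in $k$, and we need it to be exactly zero. We proceed in two stages.

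*First stage: cancellation.* Under the basic coupling [Lig], apply (1.7) separately to the positive and negative parts of $y-x$. The long-range interaction makes the two parts cancel. The smaller one decays by a constant factor on each dyadic scale along the characteristic.

*Second stage: steering.* What remains has a single sign and is essentially conserved. We remove it by modifying the rates of $y$ slightly, in proportion to the current value of the observable. The modification is spread over logarithmically many scales, so its relative entropy tends to zero. This combines the entropy argument for Mermin–Wagner theorems [Pfi] with coupling by a change of measure [Hai].

The two walks then agree in a space-time window, up to a small error in total variation. These errors are summable along a doubly exponential sequence of scales, which also proves that the limit exists.

## 2. Rigidity along the characteristics

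### 2.1. The local law.

From (1.2),
$$-\operatorname{Im}v_t(z)=\frac{b\eta}{1-bt}+\theta\sum_kr_k\phi_z(x_k),\qquad v_t'(z)=-\frac b{1-bt}-\theta\sum_k\frac{r_k}{(z-x_k)^2}. \tag{2.1}$$
In particular $|(\log v_t)'(z)|\le1/\eta$. The product form of (1.2) gives
$$-\arg v_t(z)=\int_{\mathcal S_t}\phi_z(c)\,\mathrm dc,\qquad\mathcal S_t=[a/b,\infty)\cup\bigcup_k[x_k-\theta,x_k], \tag{2.2}$$
where the half-line is absent if $b=0$. For $\eta\ge C$, a jump from $c$ to $c+1$ changes $\log v_t(z)$ by
$$\log\Big(1+\frac\theta{(z-c-1)(z-c+\theta)}\Big)=\frac\theta{(z-c)^2}+\mathrm O(|z-c|^{-3}). \tag{2.3}$$
We use Bernstein's inequality [ShW, Appendix B.6]: a real martingale $\mathcal M$ started at $0$, with jumps at most $J$ and predictable bracket at most $\Sigma$, satisfies
$$\mathbb P(\sup|\mathcal M|\ge y)\le2\exp\Big(-\frac{y^2}{2\Sigma+2Jy}\Big). \tag{2.4}$$

Call $(E,t)$ *regular at scale $T$* if there is $\zeta\in\mathbb H$ with
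$$\zeta+tv_0(\zeta)=E,\qquad\kappa\le\frac{\operatorname{Im}\zeta}T\le\kappa^{-1},\qquad v_0(\zeta)\in\mathcal V,\qquad|1+tv_0'(\zeta)|\ge\kappa.$$

**Lemma 2.1.** *In Theorem 1.3, there are $\kappa$ and $\mathcal V$ such that $(E_n,t_n)$ is regular at scale $T_n$ for large $n$, with $v_0(\zeta_n)\to v$.*

*Proof.* The convergence in Assumption 1.2 is locally uniform. The Nevanlinna representation of $V$ gives $q\geq0$ and a measure $\nu\ne0$ with
$$-\operatorname{Im}V(z)=q\eta+\int\phi_z\,\mathrm d\nu,\qquad V'(z)=-q-\int\frac{\nu(\mathrm dc)}{(z-c)^2}.$$
The imaginary part of (1.3) reads $1=\tau q+\tau\int|\zeta-c|^{-2}\nu(\mathrm dc)$. Hence
$$\operatorname{Re}(1+\tau V'(\zeta))=2\tau\int\frac{(\operatorname{Im}\zeta)^2}{|\zeta-c|^4}\,\nu(\mathrm dc)>0.$$
Hurwitz's theorem now provides $\zeta_n$. ∎

For the rest of this section $(E,t)$ is regular at a large scale $T$. In a disc $\mathcal D$ of radius $cT$ around $\zeta$ we have $|v_0'|\le C/T$, $|v_0''|\le C/T^2$ and $\operatorname{Im}v_0\le-c$. By the inverse function theorem, there is $c_1>0$ such that $w+sv_0(w)=z$ has a solution $w(z,s)\in\mathcal D$ whenever $|z-E|+|s-t|\le2c_1T$. This solution is $C$-Lipschitz in $(z,s)$, and $w(E,t)=\zeta$. For real $E'$ set $\hat v(E')=v_0(w(E',t))$, so that
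$$|\hat v(E')-v_0(\zeta)|\le C|E'-E|/T.$$

**Proposition 2.2.** *With probability at least $1-T^{-11}$,*
$$|v_s(z)-\hat v(E')|\le\frac{C\log^2T}{\eta} \tag{2.5}$$
*for all $|E'-E|\le c_1T$, $|s-t|\le\sqrt T$ and $|z-E'|\le3\sqrt T$ with $\eta\ge\log^3T$.*

*Proof.* For $w\in\mathcal D$, solve $\dot z_s=v_s(z_s)$ with $z_0=w$, until $\eta_s=\operatorname{Im}z_s$ reaches $\log^2T$. By (2.1) this happens before time $1/b$ if $b>0$. Between jumps,
$$\frac{\mathrm d}{\mathrm ds}\log v_s(z_s)=\frac b{1-bs}+v_s'(z_s)=-\theta\sum_k\frac{r_k}{(z_s-x_k)^2}.$$
This cancels the main term in the compensator of the jumps (2.3). By (2.1), the remaining drift is at most $C|\dot\eta_s|/\eta_s^2$, and the bracket grows at rate at most $C|\dot\eta_s|/\eta_s^3$.

Until $\eta_s$ reaches a level $h$, the total drift is therefore $\mathrm O(1/h)$, while the bracket and the jumps are $\mathrm O(1/h^2)$. Apply (2.4) for all dyadic $h$ and all $w$ in a net of $\mathcal D$ of mesh $1$. Outside an event of probability $e^{-c\log^2T}$, we obtain
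$$|v_s(z_s)-v_0(w)|\le\frac{C\log T}{\eta_s} \tag{2.6}$$
for all these $w$, up to the stopping time. In particular $\dot\eta_s\le-c$, and integrating (2.6) gives $|z_s-w-sv_0(w)|\le C\log^2T$.

Given $(z,s)$ as in the statement, let $w$ be the point of the net nearest to $w(z,s)$. The line $r\mapsto w+rv_0(w)$ stays above height $\log^3T-C$ for $r\le s$. So the characteristic from $w$ has not stopped by time $s$, and $|z_s-z|\le C\log^2T$. Now (2.5) follows from (2.6), the bound $|(\log v_s)'|\le1/\eta$, and $|v_0(w)-\hat v(E')|\le C/\sqrt T$. ∎

### 2.2. The trajectories.

Set $t_0=t-T^{1/3}$. For a label $k$ with $|x_k(t_0)-E|\le c_1T$, write $\hat v_k=\hat v(x_k(t_0))$, and define $\rho_k,u_k$ from $\hat v_k$ by (1.4).

**Proposition 2.3.** *With probability at least $1-T^{-10}$, (2.5) holds together with the following. At time $t_0$, every subinterval of $[E-c_1T,E+c_1T]$ of length $\log^5T$ contains a particle. For every label $k$ as above,*
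$$\Big|x_{k+j}(s)-x_k(t_0)-\frac j{\rho_k}-u_k(s-t_0)\Big|\le\log^5T\qquad\text{for }|j|\le T^{1/3},\ |s-t|\le T^{1/3}. \tag{2.7}$$

*Proof.* Suppose (2.5) holds at time $s$ around $E'$, and let $\rho',u'$ correspond to $\hat v(E')$. Apply Lemma A.1, with $\Lambda=\log^3T$, to $-\log v_s$ and to $-v_s$. By (2.2), the set $\mathcal S_s$ has density $\theta\rho'\le1-c$ in $[E'-\sqrt T,E'+\sqrt T]$, up to an error $\mathrm O(\log^4T)$. So the wall lies to the right of $E'+\sqrt T/2$. Using also (2.1), every interval $J$ within $\sqrt T/3$ of $E'$ satisfies
$$\#\{i:x_i\in J\}=\rho'|J|+\mathrm O(\log^4T),\qquad\sum_{x_i\in J}r_i=u'\rho'|J|+\mathrm O(\log^4T). \tag{2.8}$$
This proves the statement about subintervals.

Condition on the past up to $t_0$. Fix $k$, take $E'=x_k(t_0)$, and let $\bar x(s)$ be the mean of the $x_{k+j}(s)$ over $|j|\le T^{1/3}$. Stop when (2.5) fails or when $x_k$ has moved by $T^{2/5}$. Before this time, (2.8) gives
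$$x_{k+j}(s)=\bar x(s)+j/\rho_k+\mathrm O(\log^4T).$$
It also shows that $\bar x$ has drift $u_k+\mathrm O(T^{-1/3}\log^4T)$, and that its bracket over the whole time interval is $\mathrm O(1)$. By (2.4), the martingale part of $\bar x$ is $\mathrm O(\log^2T)$ outside an event of probability $e^{-c\log^2T}$. This gives (2.7) up to the stopping time, and it prevents $x_k$ from moving by $T^{2/5}$. A union bound over the $\mathrm O(T)$ labels ends the proof. ∎

### 2.3. Flat walks.

For large $K$, set
$$L=(\log K)^{10},\qquad\ell=L^3,\qquad S=K^{1/20}.$$

**Definition 2.4.** Consider a Jack walk, translated in labels, space and time, and started from a deterministic configuration at time $-S$. It is *$(v,K)$-flat* if, with probability at least $1-1/K$, the following hold for all $|s|\le S$:

(a) $|x_k(s)-k/\rho-us|\le L$ for $|k|\le2K$;

(b) $|v_s(\mathrm i\eta)-v|\le L/\eta$ for $L\le\eta\le K$.

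**Corollary 2.5.** *Let $T^{1/20}\le K\le T^{1/4}$. Condition on the past up to time $t-S$. Outside a set of pasts of probability $T^{-9}$, the walk $(x_{k+j}(t+s)-\tilde E)_{j,s}$ is $(\tilde v,K)$-flat whenever*
$$|x_k(t_0)-E|\le c_1T,\qquad|\tilde v-\hat v_k|\le\sqrt L/K,\qquad|\tilde E-x_k(t_0)-u_kT^{1/3}|\le L/2.$$

*Proof.* Since $\log^5T\le C\sqrt L$, the event of Proposition 2.3 implies (a) and (b). By Markov's inequality, its conditional probability is at least $1-1/K$ outside a set of probability $KT^{-10}$. ∎

## 3. Stochastic advection equation

### 3.1. Reduction to a window.

Fix $v\in\mathcal V$ and a large $K$, and from now on let $I=\{k:|k|\le K\}$. For $-S\le s\le\ell$ we follow the characteristic
$$z=z_s=-\sigma v,\qquad\sigma=\sigma_s=2\ell-s\in[\ell,2S].$$
Then $\dot z_s=v$, $\eta\asymp\sigma$ and $|z|+|s|\le C\sigma$.

A configuration indexed by $I$ is *close* at time $s$ if $|x_k-k/\rho-us|\le CL$ for all $k\in I$. For any $c$ within $CL$ of $k/\rho+us$ we have
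$$\phi_z(c)\asymp\frac\sigma{\sigma^2+k^2}. \tag{3.1}$$
Define the model rates and the model velocity by
$$\bar r_k(x)=|v|\prod_{j\in I\setminus\{k\}}\Big(1+\frac\theta{x_k-x_j}\Big),\qquad\bar v_x(w)=|v|\prod_{k\in I}\Big(1+\frac\theta{w-x_k}\Big).$$
As in (2.1), $\theta\sum_k\bar r_k\phi_w(x_k)=-\operatorname{Im}\bar v_x(w)$. Also $\sum_k\bar r_k=|v||I|$, by expanding at infinity.

**Lemma 3.1.** *Let $x$ be close. If $L\le\operatorname{Im}w\le\sqrt K$ and $|w-us|\le C\operatorname{Im}w$, then*
$$\bar v_x(w)=v+\mathrm O(L/\operatorname{Im}w). \tag{3.2}$$
*Moreover, there is a constant $A_0$ such that*
$$c\le\sum_{|k|\le A_0\sigma}\bar r_k(x)\phi_z(x_k)\le\sum_{k\in I}\bar r_k(x)\phi_z(x_k)\le C. \tag{3.3}$$

*Proof.* We have $\log(\bar v_x(w)/|v|)=\theta\sum_k(w-x_k)^{-1}+\mathrm O(1/\operatorname{Im}w)$. Replacing $x_k$ by $k/\rho+us$, and the sum by an integral, costs $\mathrm O(L/\operatorname{Im}w)$. The integral equals $-\mathrm i\pi\rho+\mathrm O(|w-us|/K)$. This proves (3.2).

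By (3.2) at $w=z$, the full sum in (3.3) is of order one. For $|k|>A_0\sigma$ we have $\phi_z(x_k)\le CA_0^{-1}\phi_{\mathrm iA_0\sigma}(x_k)$. By (3.2) at $w=\mathrm iA_0\sigma$, these labels contribute at most $C/A_0$. ∎

**Lemma 3.2.** *Suppose a Jack walk satisfies (a) and (b) at time $s$. Translate its labels and positions by $\mathrm O(L)$, and let $x$ be its restriction to $I$. Then its true rates satisfy*
$$\sum_{k\in I}|r_k-\bar r_k(x)|\,\phi_z(x_k)\le K^{-1/4}. \tag{3.4}$$

*Proof.* Since $|(\log v_s)'|\le1/\eta$, condition (b) survives the translation at $\eta=\sqrt K$ and $\eta=K$, with $CL$ in place of $L$.

The ratio $B=v_s/\bar v_x$ involves only the wall and the particles outside $I$. These lie at distance at least $cK$ from the origin, and the particles are $\theta$-separated. Hence $(\log B)'=\mathrm O(1/K)$ on a disc of radius $cK$. By (b) and (3.2), $B(\mathrm i\sqrt K)=1+\mathrm O(L/\sqrt K)$. Therefore
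$$r_k=B(x_k)\bar r_k=(1+\mathrm O(K^{-1/3}))\bar r_k\qquad\text{for }|k|\le K^{2/3}.$$
By (3.3), these labels contribute $\mathrm O(K^{-1/3})$.

For the other labels, $\phi_z(x_k)\le CSK^{-4/3}$. Moreover $\sum_{k\in I}(r_k+\bar r_k)\le CK$, by (2.1) and (b) at $\eta=K$. They contribute $\mathrm O(SK^{-1/3})$. ∎

### 3.2. The observable.

Let $x\le y$ be close configurations with $y_k-x_k\in\mathbb Z$. Define $f$ by (1.7), and set
$$D(x,y)=\operatorname{Im}f(z_s)=\sum_{k\in I}\ \sum_{c\in\{x_k,\dots,y_k-1\}}\phi_{z_s}(c).$$
By (3.1), $0\le D(x,y)\le CL$. We write $\partial_sD$ for the derivative through $z_s$, with $x$ and $y$ held fixed.

**Lemma 3.3.** *We have*
$$\partial_sD(x,y)+\sum_{k\in I}\big(\bar r_k(y)\phi_z(y_k)-\bar r_k(x)\phi_z(x_k)\big)=\mathrm O\Big(\frac L{\sigma^2}D(x,y)\Big). \tag{3.5}$$

*Proof.* Write $D=D(x,y)$, and pass from $x$ to $y$ by unit jumps. Summing (2.3) over these jumps gives
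$$\bar v_y(z)=\bar v_x(z)\exp\big(\theta f'(z)+\mathrm O(D/\eta^2)\big),\qquad|f'(z)|\le D/\eta.$$
With (3.2) and $D\le CL$, this yields
$$\bar v_y(z)-\bar v_x(z)=\theta vf'(z)+\mathrm O(LD/\sigma^2).$$
The sum in (3.5) equals $-\theta^{-1}\operatorname{Im}(\bar v_y(z)-\bar v_x(z))$, while $\partial_sD=\operatorname{Im}(vf'(z))$. ∎

The next lemma replaces the maximum principle. It shows that the observable also bounds from below the long-range gain in the rates.

**Lemma 3.4.** *If $x_k=y_k$, then $\bar r_k(x)\le\bar r_k(y)$. If moreover $|k|\le A_0\sigma$, then for some constant $c_0>0$,*
$$\bar r_k(x)\le\Big(1-\frac{c_0D(x,y)}\sigma\Big)\bar r_k(y). \tag{3.6}$$

*Proof.* If $\bar r_k(y)=0$, then $y_{k+1}=y_k+\theta$. This forces $x_{k+1}=x_k+\theta$, so $\bar r_k(x)=0$. Otherwise
$$\frac{\bar r_k(x)}{\bar r_k(y)}=\prod_{j\ne k}\Big(1-\frac{\theta(y_j-x_j)}{(x_k-x_j)(x_k-y_j+\theta)}\Big).$$
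The denominators are positive, and every factor lies in $[0,1]$. For $|k|\le A_0\sigma$ the denominators are at most $C(\sigma^2+j^2)$. By (3.1) the product is then at most $\exp(-cD(x,y)/\sigma)$, and $D(x,y)/\sigma\le1$. ∎

## 4. Relaxation from a comparison principle

### 4.1. Result.

**Proposition 4.1.** *Let $X$ and $Y$ be $(v,K)$-flat. There is a number $\Delta$, determined by their initial conditions, with $|\Delta|\le2L$ and the following property. Let $j\in\mathbb Z$ and $d\in\mathbb R$ be $\mathrm O(L)$, and set*
$$x_k=X_k,\qquad y_k=Y_{k+j}-d.$$
*Suppose that $y_k-x_k\in\mathbb Z$ and $|\Delta+j/\rho-d|\le A$. Then*
$$d_{\rm TV}\Big((x_k(s))_{|k|,|s|\le\ell},\ (y_k(s))_{|k|,|s|\le\ell}\Big)\le C\Big(\frac{A^2+\log\log K}{\log K}\Big)^{1/3}. \tag{4.1}$$

For the proof we run the two walks jointly. For $k\in I$, the particles $x_k$ and $y_k$ jump together at the smaller of their two rates, and the faster one jumps alone at the difference of the rates. The other particles jump separately.

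Let $\tau_0$ be the first time at which (a) or (b) fails for $X$ or $Y$. Before $\tau_0$, the configurations $x$, $y$, $x\vee y$ and $x\wedge y$ are close. Define
$$P=D(x,x\vee y),\qquad Q=D(y,x\vee y),\qquad D=P+Q=D(x\wedge y,x\vee y),\qquad M=P-Q.$$
We write $\mathcal G$ for the generator, including $\partial_s$. All bounds on drifts below are stated before $\tau_0$. The nonnegative quantities $P,Q,D$ are set to zero at $\tau_0$, which can only lower their drifts. The quantity $M$ is stopped at $\tau_0$.

Let $\omega_k=\phi_{z_{-S}}(k/\rho-uS)$, so that $\sum_I\omega_k\asymp1$. Define $\Delta$ as the average of $Y_k(-S)-X_k(-S)$ over $I$ with weights $\omega_k$. At time $-S$,
$$M=\sum_k(y_k-x_k)\omega_k+\mathrm O(L^2/S).$$
By (a) and summation by parts, $\sum_k(Y_{k+j}-Y_k-j/\rho)\omega_k=\mathrm O(L^2/S)$. Hence $|M_{-S}|\le C(A+1)$.

### 4.2. First stage: cancellation.

The jump rate of $x_k\vee y_k$ is the rate of the higher particle, or the larger of the two rates if $x_k=y_k$. By (3.4), we may replace true rates by model rates in all drifts, at a cost $\mathrm O(K^{-1/4})$.

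Apply Lemma 3.4 to the pair $y\le x\vee y$ when $y_k\ge x_k$, and to the pair $x\le x\vee y$ when $x_k\ge y_k$. It shows that the model rate of $x_k\vee y_k$ is at most $\bar r_k(x\vee y)$. For $|k|\le A_0\sigma$ it is at most
$$\big(1-c_0\min(P,Q)/\sigma\big)\,\bar r_k(x\vee y).$$
Now use (3.5) for the pair $x\le x\vee y$, and (3.3) for $x\vee y$. We obtain
$$\mathcal GP\le-\frac c\sigma\min(P,Q)+\frac{CL}{\sigma^2}P+CK^{-1/4}, \tag{4.2}$$
and the same inequality with $P$ and $Q$ exchanged.

The drift of $\min(P,Q)$ is at most the drift of whichever of the two is currently smaller. Since $\sigma\ge L^3$, it follows that
$$\mathcal G\min(P,Q)\le-\frac c\sigma\min(P,Q)+CK^{-1/4}.$$
Integrating, and using $SK^{-1/4}=K^{-1/5}$,
$$\mathbb E\min(P_s,Q_s)\le CL(\sigma_s/S)^c+CK^{-1/5}.$$
Define $s_1$ by $\sigma_{s_1}=SL^{-C_1}$, where the constant $C_1$ is large enough to make the right side $\mathrm O(1)$.

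Next, apply (3.5) to both pairs $x\le x\vee y$ and $y\le x\vee y$, and subtract. This gives $\mathcal GM=\mathrm O(L^2/\sigma^2+K^{-1/4})$. By (3.3) and (3.4), the bracket of $M$ grows at rate at most $C/\sigma$. So
$$\mathbb E|M_{s_1}|\le C(A+1)+C\sqrt{\log L}.$$
Since $D=|M|+2\min(P,Q)$ before $\tau_0$, we conclude that
$$\mathbb ED_{s_1}\le CD_0,\qquad D_0:=A+\sqrt{\log\log K}. \tag{4.3}$$
We may assume $D_0^2\le\log K$, as (4.1) is trivial otherwise.

### 4.3. Second stage: steering.

Set
$$\gamma=D_0^{1/3}(\log K)^{-2/3},\qquad Z=\min(c_0D,\gamma),\qquad h=Z/\sigma.$$
From time $s_1$ until $\tau_0\wedge\ell$, multiply the rate of $y_k$, for $|k|\le A_0\sigma$, by a factor $\chi_k\in[1-h,1+h]$ chosen as follows:

- if $y_k>x_k$, take $\chi_k=1-h$;
- if $y_k<x_k$, take $\chi_k=1+h$;
- if $y_k=x_k$, take $\chi_k$ minimizing $|\chi_k\bar r_k(y)-\bar r_k(x)|$.

The joint jumps are defined as before, using the modified rates. Probabilities and expectations now refer to this steered system, in which $X$ still has its original law.

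Abbreviate $x^\vee=x\vee y$ and $x^\wedge=x\wedge y$. We claim that, with model rates, the jumps of a label $|k|\le A_0\sigma$ contribute to $\mathcal GD$ at most
$$\bar r_k(x^\vee)\phi_z(x^\vee_k)-\bar r_k(x^\wedge)\phi_z(x^\wedge_k)-h\,\bar r_k(y)\phi_z(y_k).$$
For $x_k\ne y_k$ this follows from the monotonicity in Lemma 3.4. For $x_k=y_k$ the contribution is
$$\big(|\bar r_k(y)-\bar r_k(x)|-h\bar r_k(y)\big)_+\,\phi_z(y_k).$$
Both rates lie between $\bar r_k(x^\wedge)$ and $\bar r_k(x^\vee)$. By (3.6),
$$\bar r_k(x^\vee)-\bar r_k(x^\wedge)\ge\frac{c_0D}\sigma\,\bar r_k(x^\vee)\ge h\,\bar r_k(y),$$
and the claim follows. The other labels obey the same bound with $h=0$.

Summing over $k$, and using (3.3), (3.4) and (3.5), gives $\mathcal GD\le-cZ/\sigma+CLD/\sigma^2+CK^{-1/4}$. We have $D\le CLZ/\gamma$ and $L^2/\gamma\ll\ell\le\sigma$, so the middle term can be absorbed:
$$\mathcal GD\le-\frac{cZ}\sigma+CK^{-1/4}. \tag{4.4}$$
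Together with (4.3), this implies
$$\mathbb E\int_{s_1}^{\ell}\frac{Z_s}{\sigma_s}\,\mathrm ds\le CD_0. \tag{4.5}$$

*The cost of steering.* In the joint system, divide by $\chi_k$ the rate of every transition in which $y_k$ jumps. Under the resulting measure, $Y$ is the original Jack walk. By Girsanov's formula, the relative entropy of the steered system with respect to this measure is
$$\mathbb E\int\sum_{|k|\le A_0\sigma}r_k\,(\chi_k\log\chi_k-\chi_k+1)\,\mathrm ds\le C\,\mathbb E\int\frac{Z^2}\sigma\,\mathrm ds\le C\gamma D_0.$$
Here $r_k$ is the unmodified rate of $y_k$. We used (4.5) and the bound $\sum_{|k|\le A_0\sigma}r_k\le C\sigma$, which follows from (3.1), (3.3) and (3.4).

By Pinsker's inequality, the steered law of $Y$ is within $C\sqrt{\gamma D_0}$ of its original law in total variation. In particular,
$$\mathbb P(\tau_0\le\ell)\le2/K+C\sqrt{\gamma D_0}.$$

*Extinction.* By (4.5), there is a deterministic time $s_2\ge s_1$ with $S^{1/2}\le\sigma_{s_2}\le S^{3/4}$ and $\mathbb EZ_{s_2}\le CD_0/\log K$. Let $\tau_1$ be the first time $s\ge s_2$ at which $Z_s=\gamma$. Since $Z$ is a concave increasing function of $D$, (4.4) gives $\mathcal GZ\le CK^{-1/4}$. By optional stopping,
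$$\mathbb P(\tau_1\le\ell)\le\frac{CD_0}{\gamma\log K}.$$

Between $s_2$ and $\tau_1$, (4.4) reads $\mathcal GD\le-cD/\sigma+CK^{-1/4}$. Hence
$$\mathbb E\big[D_{-\ell}\mathbf 1_{\tau_1>-\ell}\big]\le C(\ell/S^{1/2})^c+CK^{-1/5}\le K^{-c}.$$
By (3.1), if $x_k(s)\ne y_k(s)$ for some $|k|,|s|\le\ell$ with $s<\tau_0$, then $D_s\ge c/\ell$. Optional stopping on $[-\ell,\ell]$, again with (4.4), shows that this happens before $\tau_1$ with probability at most $C\ell K^{-c}$.

Adding the errors, the left side of (4.1) is at most
$$C\sqrt{\gamma D_0}+\frac{CD_0}{\gamma\log K}+C\ell K^{-c}\le C\Big(\frac{D_0^2}{\log K}\Big)^{1/3}.$$
This proves Proposition 4.1. ∎

## 5. Local statistics

### 5.1. Construction of the limit.

Write $\|\cdot\|_m$ for the total variation distance on the window $|j|,|s|\le m$, and set
$$\varepsilon(K)=\Big(\frac{\log\log K}{\log K}\Big)^{1/3}.$$
In Proposition 4.1 take $j=0$, and take an admissible $d$ with $|\Delta-d|\le1$. The variable $\Theta_0(0)$ is unaffected by $d$. So its laws under any two $(v,K)$-flat walks are within $C\varepsilon(K)$ of each other in $\|\cdot\|_\ell$.

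As a reference, take $a=1$, $b=0$, and $N$ particles at $0,-\theta,\dots,-(N-1)\theta$. Then $v_0(z)=1+\theta N/z$. For $v\in\mathcal V$, let $\zeta=\theta N/(v-1)$ and $t=\theta N/|v-1|^2$. Then $E=\zeta+tv$ is real, $v_0(\zeta)=v$, and
$$1+tv_0'(\zeta)=1-\frac{(v-1)^2}{|v-1|^2}\ne0.$$
Thus $(E,t)$ is regular at scale $T=N$, uniformly in $v\in\mathcal V$.

Let $K_i=2^{2^i}$ and $N=K_i^8$. Let $k$ be the label of the particle nearest to $E$ at time $t_0$, and let $\Pi_i$ be the law of $\Theta_k(t)$. Take $K_{i-1}\le K\le K_i$ and $|\tilde v-v|\le1/K$. By Corollary 2.5, up to an error $CN^{-9}$, the law $\Pi_i$ is a mixture of laws of $\Theta_0(0)$ under $(\tilde v,K)$-flat walks.

Comparing $\Pi_i$ and $\Pi_{i+1}$ at the common scale $K_i$ gives
$$\|\Pi_i-\Pi_{i+1}\|_{\ell(K_i)}\le C\varepsilon(K_i)\le C(i2^{-i})^{1/3}.$$
These bounds are summable, so $\Pi_i$ converges in every $\|\cdot\|_m$. The limits are consistent in $m$ and define $\mathbf P_{\theta,v}$. Moreover, every $(v,K)$-flat walk satisfies
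$$\big\|\operatorname{Law}(\Theta_0(0))-\mathbf P_{\theta,v}\big\|_\ell\le C\Big(\frac{\log\log K}{\log K}\Big)^{1/3}. \tag{5.1}$$

The reference walks are flat for $v$ and for $\tilde v$ at the same time. Hence $\|\mathbf P_{\theta,v}-\mathbf P_{\theta,\tilde v}\|_\ell\le C\varepsilon(K)$ when $|v-\tilde v|\le1/K$. In particular $\mathbf P_{\theta,v}$ is continuous in $v$ for each $\|\cdot\|_m$.

Using the label $k+1$ in place of $k$ gives the same limit, so the gaps at time $0$ are stationary. By (a) and (5.1), $\mathsf x_j(0)/j\to1/\rho$ in probability as $j\to\infty$, since $L=\ell^{1/3}$. The ergodic theorem then gives $\mathbf E_{\theta,v}\,g=1/\rho$.

### 5.2. Proof of Theorem 1.3.

We drop the index $n$ and take $K=T^{1/8}$. By Lemma 2.1, the results of Section 2 apply, and $v_0(\zeta)\to v$.

*Proof of (i).* We first check that $x_k(t_0)=E+\mathrm o(T)$ in probability. The upper bound holds because particles only move to the right. For the lower bound, fix a small $\delta>0$. By Proposition 2.3, some particle lies in $[E-\delta T,E-\delta T/2]$ at time $t_0$, and it moves by $\mathrm O(T^{1/3})$ up to time $t$. Particle $k$ is to its right at time $t$ with probability tending to one, hence also at time $t_0$.

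It follows that $\hat v_k\to v$ in probability. Given the past up to time $t-S$, Corollary 2.5 and (5.1) show that the law of $\Theta_k^m(t)$ is within $C\varepsilon(K)$ of $\mathbf P_{\theta,\hat v_k}$, with probability tending to one. Continuity in the slope proves (i).

*Proof of (ii).* Let $\varphi$ be continuous with compact support. For $E'\in\mathbb G$ with $E\le E'\le E+T^{1/4}$, set
$$\Phi(E')=\sum_k\varphi(x_k(t)-E')\,F(\Theta^m_k(t)).$$
This is bounded, because the particles are $\theta$-separated.

By Proposition 2.3, with high probability there is a label $k$, determined at time $t_0$, with $|x_k(t_0)+u_kT^{1/3}-E'|\le C\log^5T$. For this label $|\hat v_k-v_0(\zeta)|\le CT^{-2/3}$. By Corollary 2.5, the walk centered at label $k$ and position $E'$ is conditionally $(v_0(\zeta),K)$-flat.

Let $X$ and $Y$ be two such flat walks, centered at $E$ and at $E'$. The admissible shifts $d$ in Proposition 4.1 form a coset $d_0+\theta j+\mathbb Z$, with $d_0\in\mathbb G$. Given $\delta>0$, there is $A(\delta)$ such that every interval of length $A(\delta)$ contains an integer $j$ for which this coset meets $[-\delta,\delta]$. For rational $\theta$ we can even take $d=0$. For irrational $\theta$ this is the minimality of the rotation by $\theta$.

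Choose such a $j$ within $A(\delta)$ of $-\rho\Delta$. The sum defining $\Phi$ is invariant under relabeling, and by (a) it involves only labels of size $\mathrm O(L)$. So (4.1) gives
$$|\mathbb E\Phi(E')-\mathbb E\Phi(E)|\le\mathrm o(1)+C_{\varphi,F}\sup_{|c-c'|\le\delta}|\varphi(c)-\varphi(c')|,$$
uniformly in $E'$. Since $\delta$ is arbitrary, the left side tends to zero.

Now average over $E'$ with respect to the Haar measure of $\mathbb G$. Up to an error $\mathrm o(1)$, the average of $\Phi(E')$ equals
$$T^{-1/4}\Big(\int_{\mathbb G}\varphi\Big)\sum_{k:\ E\le x_k(t)\le E+T^{1/4}}F(\Theta^m_k(t)).$$
By (2.7), apart from $\mathrm O(\log^5T)$ terms, this sum runs over $\lfloor\rho T^{1/4}\rfloor$ consecutive labels determined at time $t_0$, where $\rho$ is computed from $v_0(\zeta)$. The proof of (i) applies uniformly to these labels. Therefore
$$\mathbb E\Phi(E)\to\rho\Big(\int_{\mathbb G}\varphi\Big)\mathbf E_{\theta,v}F. \tag{5.2}$$

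A label $k$ is the first one with $x_k(t)\ge E$ exactly when $0\le x_k(t)-E<x_k(t)-x_{k-1}(t)$. We may assume $F,\psi\ge0$. For each of the countably many possible values $g_0$ of this gap, apply (5.2) to $F\mathbf 1_{g=g_0}$, with $\varphi$ approximating $\psi\mathbf 1_{[0,g_0)}$ from above and below. For $F=\psi=1$ the limits add up to $\rho\,\mathbf E_{\theta,v}g=1$. So no mass escapes, and we may sum over $g_0$ to obtain (1.5). ∎

**Remark 5.1.** Apart from the Markov property after $t_0$, this proof uses only Proposition 2.3 and Corollary 2.5, whose exceptional events have probability at most $T^{-9}$. So (ii) remains true after conditioning on any event determined by time $t_0$ whose probability is at least $T^{-2}$.

### 5.3. Proof of Corollary 1.4.

Consider the Jack walk started from $x_i=\theta i-\lambda_i$, with $T=\sqrt n$, $b=1/T$ and $a=b\theta N$. A jump from the position $\theta i-j$ removes the box $(i,j)$.

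Comparing the coefficients of $1/z$ in (1.2) shows that the total rate is $b|\lambda(t)|/(1-bt)$, where $\lambda(t)$ is the current diagram. So the jump times are the order statistics of $n$ independent uniform variables on $[0,T]$. They are independent of the order of removal, and this order is the one that defines $\mathsf T$.

For the empty diagram, the right side of (1.2) at $t=0$ is $-bz$. Summing (2.3) over the boxes of $\lambda$ gives $v_0(Tz)\to V(z)$, with $V$ as in (1.6). This function is not affine, because $z^2\log(-V(z)/z)\to-\theta$ as $z\to\mathrm i\infty$. Thus Assumption 1.2 holds. Also $\tau<1$, since $\operatorname{Im}V(\zeta)<-\operatorname{Im}\zeta$.

Condition on the event that exactly $\lfloor Tt_0\rfloor$ boxes are removed by time $t_0$. This event has probability at least $c/T$, and it does not change the law of $\mathsf T$. By Remark 5.1, the conclusion of Theorem 1.3(ii) still holds.

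A compact space-time window meets only a tight number of trajectories, because the trajectories are ordered and monotone. Hence the point process of jumps, centered at $(E,t)$, converges to $\Xi_{\theta,v}$.

Under the conditioning, the number of boxes removed by time $s=t+\mathrm O(1)$ has mean $Ts+\mathrm O(1)$ and variance $\mathrm O(T^{4/3})$. By monotonicity, this number is $T(s+\mathrm o(1))$ in probability, uniformly in such $s$. So the box $(i,j)$ removed at time $s$ satisfies
$$\frac{n-\mathsf T(i,j)}{\sqrt n}=s+\mathrm o(1).$$
Replacing jump times by entries therefore does not change the limit. ∎

## Appendix

**Lemma A.1.** *Let $F$ be holomorphic on $\mathbb H$, with $\operatorname{Im}F(z)=q\eta+\int\phi_z\,\mathrm d\mu$, where $q\ge0$ and $\mu\ge0$. Let $2\le\Lambda\le H$. Suppose that $|F(z)-F_0|\le\Lambda/\eta$ for $|\operatorname{Re}z|\le H$ and $\Lambda\le\eta\le2H$. Then for $-H\le E_1<E_2\le H$,*
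$$\big|\pi\mu([E_1,E_2])-(E_2-E_1)\operatorname{Im}F_0\big|\le C(1+|F_0|)\,\Lambda\log H.$$

*Proof.* Deform the segment $[E_1,E_2]+\mathrm i\Lambda$ into the other three sides of the rectangle whose top is at height $H$. This gives
$$\int_{E_1}^{E_2}\operatorname{Im}F(E+\mathrm i\Lambda)\,\mathrm dE=(E_2-E_1)\operatorname{Im}F_0+\mathrm O(\Lambda\log H).$$
The left side equals $q\Lambda(E_2-E_1)+\int\Psi\,\mathrm d\mu$, where $\Psi(c)=\int_{E_1}^{E_2}\phi_{E+\mathrm i\Lambda}(c)\,\mathrm dE$. The hypothesis at height $H$ gives $q\le(1+|F_0|)/H$.

If $d$ is the distance from $c$ to $\{E_1,E_2\}$, then
$$|\Psi(c)-\pi\mathbf 1_{[E_1,E_2]}(c)|\le C\min\Big(1,\frac\Lambda d,\frac{\Lambda H}{d^2}\Big)\le C\Lambda\sum_{j=1,2}\sum_h\phi_{E_j+\mathrm ih}(c),$$
where $h$ runs over the dyadic multiples of $\Lambda$ up to $2H$. Each $\phi_{E_j+\mathrm ih}$ has $\mu$-integral at most $1+|F_0|$, and there are $\mathrm O(\log H)$ terms. ∎

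## References

[Agg] A. Aggarwal, *Universality for lozenge tiling local statistics*, Ann. of Math. 198 (2023).

[Bia] P. Biane, *Representations of symmetric groups and free probability*, Adv. Math. 138 (1998).

[BBFM] J. Borga, C. Boutillier, V. Féray, P.-L. Méliot, *A determinantal point process approach to scaling and local limits of random Young tableaux*, Ann. Probab. 53 (2025).

[BGG] A. Borodin, V. Gorin, A. Guionnet, *Gaussian asymptotics of discrete β-ensembles*, Publ. Math. IHÉS 125 (2017).

[Bou] P. Bourgade, *Extreme gaps between eigenvalues of Wigner matrices*, J. Eur. Math. Soc. 24 (2022); arXiv:1812.10376.

[BEYY] P. Bourgade, L. Erdős, H.-T. Yau, J. Yin, *Fixed energy universality for generalized Wigner matrices*, Comm. Pure Appl. Math. 69 (2016).

[Bt] C. Boutillier, *The bead model and limit behaviors of dimer models*, Ann. Probab. 37 (2009).

[Dys] F. Dyson, *A Brownian-motion model for the eigenvalues of a random matrix*, J. Math. Phys. 3 (1962).

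[ESY] L. Erdős, B. Schlein, H.-T. Yau, *Universality of random matrices and local relaxation flow*, Invent. Math. 185 (2011).

[GH] V. Gorin, J. Huang, *Dynamical loop equation*, Ann. Probab. 52 (2024).

[GP] V. Gorin, L. Petrov, *Universality of local statistics for noncolliding random walks*, Ann. Probab. 47 (2019).

[GR] V. Gorin, M. Rahman, *Random sorting networks: local statistics via random matrix laws*, Probab. Theory Related Fields 175 (2019).

[GS] V. Gorin, M. Shkolnikov, *Multilevel Dyson Brownian motions via Jack polynomials*, Probab. Theory Related Fields 163 (2015).

[GuH] A. Guionnet, J. Huang, *Rigidity and edge universality of discrete β-ensembles*, Comm. Pure Appl. Math. 72 (2019).

[Hai] M. Hairer, *Exponential mixing properties of stochastic PDEs through asymptotic coupling*, Probab. Theory Related Fields 124 (2002).

[Hua] J. Huang, *β-nonintersecting Poisson random walks: law of large numbers and central limit theorems*, Int. Math. Res. Not. (2021).

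[HL] J. Huang, B. Landon, *Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials*, Probab. Theory Related Fields 175 (2019).

[HXX] J. Huang, S. Xu, Y. Xu, *Dynamical edge universality and the Airy$_\beta$ line ensemble*, arXiv:2611.25364.

[Ker] S. Kerov, *Anisotropic Young diagrams and Jack symmetric functions*, Funct. Anal. Appl. 34 (2000).

[KOR] W. König, N. O'Connell, S. Roch, *Non-colliding random walks, tandem queues, and discrete orthogonal polynomial ensembles*, Electron. J. Probab. 7 (2002).

[LSY] B. Landon, P. Sosoe, H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. 346 (2019).

[Lig] T. Liggett, *Coupling the simple exclusion process*, Ann. Probab. 4 (1976).

[Pfi] C.-E. Pfister, *On the symmetry of the Gibbs states in two dimensional lattice systems*, Comm. Math. Phys. 79 (1981).

[PR] B. Pittel, D. Romik, *Limit shapes for random square Young tableaux*, Adv. in Appl. Math. 38 (2007).

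[ShW] G. Shorack, J. Wellner, *Empirical Processes with Applications to Statistics*, SIAM, 2009.

[SW] P. von Soosten, S. Warzel, *Non-ergodic delocalization in the Rosenzweig–Porter model*, Lett. Math. Phys. 109 (2019).

[Sun] W. Sun, *Dimer model, bead and standard Young tableaux: finite cases and limit shapes*, arXiv:1804.03414.

[Xu] J. Xu, *Airy limit for the Jack process and topological expansion*, arXiv:2609.03532.
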